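\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\mr}{{\mathbb R}}
\newcommand{\D}{{\mathscr D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Z}{{\mathcal Z}}

\begin{document}

\title{A Smooth Stationary Rotating Black Hole with a Red-Shifting Ergoregion Must be Axisymmetric in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The rigidity theorem of Hollands, Ishibashi and Wald assumes that the spacetime is analytic. In $4$ dimensions this assumption has recently been removed, by methods special to that dimension. We prove a global rigidity theorem for smooth black holes with non-degenerate horizons in all dimensions. Analyticity is replaced by an open condition on the metric and its first derivatives in the ergoregion, which says that light rays of zero energy are red-shifted. We show that this condition forces the metric to be analytic in the whole exterior and across the horizon. For geometries whose symmetry orbits are timelike, the condition is equivalent to the absence of trapped null geodesics of zero energy. A smooth stationary rotating black hole whose ergoregion is $C^1$-close to such a non-trapping geometry is therefore exactly axisymmetric. This applies near every non-extremal Myers-Perry black hole in odd dimensions, and near every Emparan-Reall black ring.
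\end{abstract}

\section{Introduction}

A stationary black hole is called rotating if its stationary Killing field $t^a$ fails somewhere to be normal to the event horizon. Hawking~\cite{H72} showed that an analytic rotating black hole in $4$ dimensions has a second Killing field, normal to the horizon, and is axisymmetric. Hollands, Ishibashi and Wald~\cite{HIW} proved this in every dimension $n\ge4$ for non-degenerate horizons; see also Moncrief and Isenberg~\cite{MI}. The theorem was later extended to degenerate horizons obeying a diophantine condition~\cite{HI} and to effective field theories~\cite{HIR}. All of these results assume analyticity. Where $t^a$ is timelike this costs nothing, because the stationary field equations are elliptic there~\cite{MzH}. In the ergoregion they are hyperbolic, and there is no local reason for a solution to be analytic.

For $n=4$ much is now known about smooth solutions. Alexakis, Ionescu and Klainerman constructed the second Killing field near the horizon~\cite{AIK1}, and globally under smallness assumptions~\cite{AIK2}. Ionescu and Klainerman~\cite{IK} conjectured that it suffices to exclude trapped null geodesics of \emph{zero energy}, i.e., orthogonal to $t^a$. Recent preprints of Radu~\cite{R} treat this conjecture and the case of small angular momentum. Those of Huang, Li, Li and Zhu~\cite{HLLZ} and of Alexakis~\cite{A} obtain rigidity, under global regularity hypotheses, without any smallness or non-trapping assumption. For $n>4$, Petersen~\cite{P} constructed the second Killing field of a smooth vacuum solution in a neighborhood of the horizon. We know of no published result that carries it through the ergoregion.

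The recent arguments use $n=4$ in an essential way. One of them applies the Harrison transformation and identifies the solution with Kerr. The others use circularity and the $2$-dimensional orbit space to sweep out the ergoregion by pseudo-convex hypersurfaces, across which Killing fields extend by Carleman estimates. For $n>4$ there is no single model solution, and the two Killing fields that one is guaranteed near the horizon have an orbit space of dimension at least $3$.

We shall not extend the Killing field directly. We shall instead \emph{prove} that the metric is analytic, and then apply~\cite{HIW}. Our hypothesis is that there are finitely many stationary vector fields $X_i^a$ such that the largest of the frequencies $|k_aX_i^a|$ strictly decreases along every zero-energy null geodesic with tangent $k^a$. We call this the \emph{red-shift condition}. It involves no symmetry beyond stationarity, no smallness, and no restriction on the ergosurface. It is needed only at points where the metric is not already known to be analytic, so the analytic case is included. The resulting statements are Theorems 1 and 2. We also show that, for a geometry with timelike symmetry orbits, the red-shift condition is equivalent to the non-trapping condition of~\cite{IK}. Since the condition is open in the $C^1$ topology, rigidity holds near every such non-trapping geometry, with no bound on higher derivatives (Theorem 3). We do not prove that every smooth stationary black hole satisfies the condition, and we do not treat degenerate horizons.

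The idea is the following. Differentiating the wave equation for the curvature $m$ times along a red-shifting vector field produces a damping term of strength proportional to $m$. If the metric is not analytic, some derivative of high order is much larger than all lower ones, and then nothing in its equation can balance the damping. The difficulty is that each $X_i^a$ is red-shifting only in those directions in which it measures the highest frequency. We deal with this by maximizing over all words in the $X_i^a$. A maximizing word turns out to concentrate, in phase space, where its frequent letters measure the highest frequency. The estimates are covariant, and no gauge is chosen in the ergoregion.

The strengthening of the horizon red-shift under differentiation is due to Dafermos and Rodnianski~\cite{DR}. Analyticity at a horizon is known for static vacuum metrics~\cite{C} and for linear waves on certain analytic backgrounds~\cite{GZ,PV}. Propagation of analyticity for nonlinear hyperbolic equations goes back to Alinhac and M\'etivier~\cite{AM}. Laurent and Loyola~\cite{LL} proved global results of this type for semilinear waves, and pointed out their possible relevance to black hole rigidity.

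We treat the vacuum equations first, and add matter in section~\ref{s4}. The signature is $(-,+,\dots,+)$, and $\Box=\nabla^a\nabla_a$. A tensor field is called stationary if it is invariant under the flow of $t^a$.

\section{Proof of analyticity}\label{s2}

Let $(M,g_{ab})$ be a smooth, asymptotically flat vacuum spacetime of dimension $n\ge4$, with a complete Killing field $t^a$ that is timelike near infinity. Let $\D$ be the domain of outer communication, and let $H$ be the part of the black hole event horizon to the future of ${\mathscr I}^-$. We call the spacetime a \emph{regular stationary black hole} if the following hold.
\begin{enumerate}
\item[(i)] $\D$ is globally hyperbolic, and $H\cong\mr\times\Sigma$ is a smooth hypersurface, with $\Sigma$ compact and connected.
\item[(ii)] An invariant neighborhood of $\D\cup H$ is a product $\mr\times Q$ in which $t^a$ generates the translations of $\mr$. The closed ergoregion
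\[
\E=\{x\in(\D\cup H)/\mr:\ t^at_a\ge0\}
\]
is compact.
\item[(iii)] $H$ is non-degenerate, $\kappa>0$.
\end{enumerate}
Here $\kappa$ is defined as in~\cite{HIW}. One writes $t^a=n^a+s^a$ on $H$, with $n^a$ normal to $H$ and $s^a$ tangent to an invariant foliation by cross-sections. Then $n^a\nabla_an^b=\alpha n^b$, and $\kappa$ is the mean value of $\alpha$ on $\Sigma$.

We use two facts that are proved for smooth metrics in section 2 of~\cite{HIW}. The expansion of $H$ vanishes. There are also Gaussian null coordinates, with a stationary coordinate $r$ that is positive on the exterior side, in which
\[
g=2(\dd r-r\alpha\,\dd u-r\beta_A\dd x^A)\,\dd u+\gamma_{AB}\,\dd x^A\dd x^B,
\qquad \alpha|_H=\kappa .
\]
In these coordinates $\nabla^ar$ is future-directed and null on $H$, and $\nabla^ar\nabla_ar=2\kappa r+O(r^2)$. Hence $\nabla^ar$ is future-directed and timelike for small $r<0$.

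We identify stationary functions with functions on $Q$, and covectors on $Q$ with spacetime covectors that annihilate $t^a$. Integrals over $Q$ are taken with the spacetime volume per unit Killing time, so that Gauss's theorem holds for stationary currents. We also fix an auxiliary Riemannian metric on $Q$.

For a stationary vector field $X^a$ and a vector $k^a$, put
\begin{equation}
\omega_X(k)=-k^aX_a,\qquad \dot\omega_X(k)=-k^ak^b\nabla_aX_b .
\end{equation}
Thus $\dot\omega_X$ is the derivative of $\omega_X$ along the affinely parametrized geodesic with tangent $k^a$. For a compact set ${\mathcal C}\subset Q$, let $\Z({\mathcal C})$ be the set of future-directed null vectors over ${\mathcal C}$ with $k^at_a=0$. It is compact modulo scaling.

\paragraph{Definition.} The \emph{red-shift condition} holds on ${\mathcal C}$ if there are finitely many smooth stationary vector fields $X_i^a$ such that, for every $k\in\Z({\mathcal C})$ and every $i$,
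\begin{equation}\label{RS}
|\omega_i(k)|=\max_{i'}|\omega_{i'}(k)|\quad\Longrightarrow\quad \omega_i(k)\,\dot\omega_i(k)<0 ,
\end{equation}
where $\omega_i=\omega_{X_i}$.

\medskip
The condition is open: the same fields satisfy \eqref{RS} at all points near ${\mathcal C}$, and for all stationary metrics whose $1$-jet is close to that of $g_{ab}$. Indeed, a violation of \eqref{RS} is a closed condition on the point, the $1$-jet and the normalized vector $k^a$. A sequence of violations would therefore have a subsequence converging to a violation for $g_{ab}$ over ${\mathcal C}$.

We say that $g_{ab}$ is analytic at a point if its components are analytic in some smooth chart around that point. Let $S\subset Q$ be the closed set where this fails, and let $S_0=S\cap(\D\cup H)/\mr$. The metric is analytic wherever $t^a$ is timelike (see~\cite{MzH} and Appendix~\ref{sA}), so $S_0$ is a compact subset of $\E$. \emph{We assume for the rest of this section that the red-shift condition holds on $S_0$.} Our aim is to show that $S_0$ is empty.

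From here on, the field equations enter through a wave equation. Let $\Psi$ be a finite list of stationary covariant tensor fields that includes the Riemann tensor, is analytic off $S$, and satisfies
\begin{equation}\label{wave}
\Box\Psi=\Psi*\Psi+\Psi*\nabla\Psi .
\end{equation}
The star denotes a bilinear expression built from the metric with constant coefficients. In vacuum we take $\Psi=R_{abcd}$, and \eqref{wave} follows from the Bianchi identity. The last term is included for use in section~\ref{s4}.

We first fix a domain and a convenient family of vector fields. Choose $\delta>0$ so small that $\nabla^ar$ is timelike for $-\delta\le r<0$, and that the red-shift condition holds on
\[
S_\delta=S_0\cup\big(S\cap\{-\delta\le r\le0\}\big).
\]
This is possible by openness, since the compact sets $S_\delta$ decrease to $S_0$. Let $O\subset Q$ be a compact domain with smooth boundary, consisting of the collar $\{-\delta\le r\le0\}$ and a part of $\D/\mr$, and containing $\E$ in its interior. It has an inner boundary $\partial_{\rm in}=\{r=-\delta\}$ and an outer boundary disjoint from $S$.

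Let $Y_i^a$ be fields satisfying \eqref{RS} on $S_\delta$, extended smoothly to $Q$. Adjoin finitely many small stationary fields, so that the $Y_i^a$ span the spacetime tangent space over every point of $O$. If the new fields are small enough they never attain the maximum in \eqref{RS}, so \eqref{RS} persists. Next, for a large constant $\eta$ to be fixed below, choose a smooth function $\phi(r)$ on the collar with
\[
-1\le\phi\le0,\quad \phi'\ge0,\quad \phi'=\eta\ \text{ near } r=-\delta,\quad \phi=0\ \text{ for } r\ge-\tfrac34\delta .
\]
Extend it by zero to the rest of $O$, and set
\begin{equation}
X_i^a=\e^{\phi}\,Y_i^a .
\end{equation}
This does not alter which indices attain the maximum, and it changes $\dot\omega_i/\omega_i$ by $k^a\nabla_a\phi\le0$. So the $X_i^a$ also satisfy \eqref{RS} on $S_\delta$. Since they span, any smooth stationary tensor field on $O$ can be expanded in their tensor products with smooth coefficients.

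We call the indices $i$ letters. For a word $I=i_1\cdots i_j$ of length $|I|=j$, let $w_I$ be the vector-valued function on $O$ obtained from
\begin{equation}
X_{i_1}^{a_1}\cdots X_{i_j}^{a_j}\,\nabla_{a_1}\cdots\nabla_{a_j}\Psi
\end{equation}
by contracting the indices of $\Psi$ with the fields $X_i^a$ in all possible ways. The number of its components does not depend on $I$. We write $X_I$ for the differential operator $X_{i_1}\cdots X_{i_j}$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(O)$. Fix an integer $s>(n-1)/2$, put $d=s+2$, and define
\begin{equation}
A_j=\max_{|I|=j}\|w_I\|,\qquad B_j=C_0\,\lambda^{(j-d)_+}\,(j-d)_+!\,,
\end{equation}
where $C_0=1+\max_{j\le d}A_j$ and $\lambda\ge1$. Majorants of this form are classical~\cite{F}. They are non-decreasing and satisfy $(j+1)B_j\le(d+1)B_{j+1}$.

We want to show that, for some $\lambda$, one has $A_j\le B_j$ for all $j$. Suppose this is false. Then for each $\lambda$ there is a first index $m=m(\lambda)$ with $A_m>B_m$, and $m\to\infty$ as $\lambda\to\infty$. Moreover
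\begin{equation}\label{small}
\frac{mB_{m-1}}{A_m}\le\frac{m}{\lambda(m-d)}\longrightarrow0 .
\end{equation}
Put $\hat w_I=w_I/A_m$. In what follows $o(\cdot)$ and $O(\cdot)$ refer to $\lambda\to\infty$. They are uniform in the words involved, and for functions they refer to $L^2(O)$. Constants are independent of $\lambda$.

\paragraph{Lemma 1.} Under this supposition, the following hold.
\begin{enumerate}
\item[(a)] Fix $l\ge1$. If $|I|=m-l$ and $|J|=l$, then
\[
X_J\hat w_I=\hat w_{JI}+o(1),\qquad \|\hat w_I\|_{H^{l-1}}=o(1/m).
\]
In particular $\|X_J\hat w_I\|\le1+o(1)$, and $\hat w_I$ is bounded in $H^l(O)$.
\item[(b)] Let $I'$ be obtained from $I$ by moving one letter to another position. Then $\hat w_I-\hat w_{I'}$ is $o(1)$ if $|I|=m$, and is $o(m)$ if $|I|=m+1$.
\item[(c)] Let $|J|=m-1$. Let $m_i$ be the number of occurrences of $i$ in $J$, and let $J(i)$ be $J$ with the first of them deleted. Then
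\begin{equation}\label{boxw}
\frac1m\,\Box\hat w_J=2\sum_{i:\,m_i>0}\frac{m_i}{m}\,(\nabla^aX_i^b)\nabla_a\nabla_b\hat w_{J(i)}+o(1).
\end{equation}
\end{enumerate}

\noindent{\bf Proof}: (a) Let $|I|=j$. By the Leibniz rule, $X_iw_I-w_{iI}$ is a sum of at most $C(j+1)$ terms $c\,w_{I'}$ with $|I'|=j$. The coefficients $c$ come from expanding the fields $\nabla_{X_i}X_{i'}$, so they belong to a fixed finite set of smooth matrices. Iterating gives, for $|J|=l$,
\begin{equation}\label{iter}
\|X_Jw_I-w_{JI}\|\le C_l\sum_{p=0}^{l-1}(j+1)^{l-p}A_{j+p}.
\end{equation}
For $j+l\le m$, the right side is at most $C_l(j+1)B_{j+l-1}$, with a new constant $C_l$. Since the $X_i^a$ span, it follows that
\begin{equation}\label{sob}
\|w_I\|_{H^l}\le C_lB_{j+l}\qquad\text{if } j+l<m .
\end{equation}
These two bounds and \eqref{small} prove (a).

(b) We first estimate products. For $m-2\le p\le m$, put
\[
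\Pi_p=\sum_{j=0}^p\binom pj\max_{|I|=j,\ |J|=p-j}\big\|\,|w_I|\,|w_J|\,\big\| .
\]
We claim that, for large $\lambda$,
\begin{equation}\label{prod}
\Pi_{m-2}\le CB_{m-2},\qquad \Pi_{m-1}\le CB_{m-1},\qquad \Pi_m\le CA_m .
\end{equation}
By symmetry it suffices to sum over $j\le p/2$. For such $j$, \eqref{sob} and the Sobolev inequality give $\sup|w_I|\le CB_{j+s}$. The term $j=0$ is thus at most $CA_p$. For $1\le j\le p/2$ we have $A_{p-j}\le B_{p-j}$, and
\[
\binom pj\frac{B_{j+s}B_{p-j}}{B_p}
=C_0\,\lambda^{(j-2)_+-j}\,\frac{(j-2)_+!}{j!}\cdot\frac{p!\,(p-j-d)!}{(p-d)!\,(p-j)!}\le\frac{C}{j^2},
\]
because the last fraction is at most $4^d$ when $p\ge4d$. Summing proves \eqref{prod}.

Now let $|I|=p+2$, and exchange the letters in positions $l+1$ and $l+2$. By the Ricci identity, the change in $w_I$ is a sum of at most $Cm$ components of $\nabla^l(R*\nabla^{p-l}\Psi)$, each with a single contraction. We expand that contraction using $g^{ab}=\sum c^{ii'}X_i^aX_{i'}^b$. The Leibniz rule produces $\binom lj\le\binom pj$ terms with $j$ derivatives on $R$. One exchange therefore costs at most $Cm\Pi_p$, and moving a letter costs at most $Cm^2\Pi_p$. By \eqref{prod} and \eqref{small}, this is $o(A_m)$ for $p=m-2$ and $o(mA_m)$ for $p=m-1$.

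(c) Apply $\Box$ to the function $w_J$ and distribute the derivatives. There are four kinds of terms.

If both derivatives fall on $\nabla^{m-1}\Psi$, we obtain $\sum c^{ii'}w_{ii'J}$. By (b), this equals $\sum c^{ii'}w_{Jii'}+o(mA_m)$. The last sum consists of components of $\nabla^{m-1}\Box\Psi$. By \eqref{wave}, its norm is at most $C(\Pi_{m-1}+\Pi_m)=O(A_m)$.

If both derivatives fall on the vector fields, we obtain $O(m^2)$ terms with words of length $m-1$. Their sum is $O(m^2B_{m-1})=o(mA_m)$.

If one derivative falls on $\nabla^{m-1}\Psi$ and the other on a field contracted with an index of $\Psi$, we obtain boundedly many terms, each of which is $O(A_m)$.

In the remaining terms, one derivative falls on $\nabla^{m-1}\Psi$ and the other on a field $X_i^b$ belonging to a letter of $J$. Each such term occurs twice. Expand $\nabla^aX_i^b$ in the products $X_{i'}^aX_{i''}^b$. The word that appears is $i'$ followed by $J$, with the given occurrence of $i$ replaced by $i''$. At most two moves turn it into $i'i''J(i)$. By (b) and (a), after division by $A_m$, the corresponding function is
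\[
X_{i'}X_{i''}\hat w_{J(i)}+o(1)=X_{i'}^aX_{i''}^b\nabla_a\nabla_b\hat w_{J(i)}+o(1).
\]
Summing over the $m-1$ positions gives \eqref{boxw}. \hfill$\Box$

\medskip
We shall use the microlocal defect measures of G\'erard and Tartar~\cite{G,T}, in the following form. Let a sequence $v$ be bounded in $H^l(O)$ and tend to zero in $H^{l-1}(O)$. After passing to a subsequence, there is a finite positive measure $\nu$ on the unit cosphere bundle of the interior of $O$ such that
\begin{equation}\label{mdm}
\langle Pv,v\rangle\longrightarrow\int\sigma(P)\,\dd\nu .
\end{equation}
This holds for every classical scalar pseudodifferential operator $P$ of order $2l$ whose kernel has compact support in the interior; $\sigma(P)$ is its principal symbol. Adding a sequence that tends to zero in $H^l$ does not change $\nu$. If $D$ is a differential operator of order $p<l$, the measure of $Dv$ in $H^{l-p}$ is $|\sigma(D)|^2\nu$. We regard a covector $k_a$ on $Q$ as a vector $k^a$ orthogonal to $t^a$, so that $|\sigma(X_i)|=|\omega_i|$.

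\paragraph{Lemma 2.} If $\eta$ is sufficiently large, there is a $\lambda$ such that $A_j\le B_j$ for all $j$.

\medskip
\noindent{\bf Proof}: Otherwise Lemma 1 applies. For each $\lambda$ choose a word $i_0J$ of length $m$ with $\|\hat w_{i_0J}\|=1$. Pass to a sequence $\lambda\to\infty$ along which $i_0$ is fixed and $m_i/m\to\theta_i$. Then $\sum\theta_i=1$. Call the letter $i$ \emph{frequent} if $\theta_i>0$. Put $v=\hat w_J$, and put $v_i=\hat w_{J(i)}$ for frequent $i$. Lemma 1 gives
\begin{gather}
\|v\|=o(1/m),\qquad \|X_{i'}v\|\le1+o(1),\qquad \|X_{i_0}v\|\to1,\label{v1}\\
\|v_i\|_{H^1}\to0,\qquad \|X_{i'}X_{i''}v_i\|\le1+o(1),\qquad \|X_iv_i-v\|_{H^1}\to0,\label{v2}\\
\frac1m\,\Box v=2\sum_i\theta_i\,(\nabla^aX_i^b)\nabla_a\nabla_bv_i+o(1).\label{v3}
\end{gather}
The last statement of \eqref{v2} holds because the words $i'iJ(i)$ and $i'J$ differ by one move. In particular $\|\Box v\|=O(m)$.

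Let $T_{ab}=\nabla_av\cdot\nabla_bv-\frac12g_{ab}\nabla^cv\cdot\nabla_cv$. If $Z^a$ is a fixed stationary field vanishing near the outer boundary, Gauss's theorem gives
\begin{equation}\label{energy}
\langle\Box v,Zv\rangle+\int_{\partial_{\rm in}}T_{ab}Z^a\nabla^br=-\int_OT_{ab}\nabla^aZ^b=O(1),
\end{equation}
where the boundary integral is taken with a smooth positive measure.

\medskip
\emph{Step 1: the sequence does not escape to the inner boundary.} In this step, constants called $C$ are independent of $\eta$ as well. Since $|\phi|\le1$, eqs.~\eqref{v1} and \eqref{v2} give $\limsup\|v\|_{H^1}\le C$ and $\limsup\|v_i\|_{H^2}\le C$. Insert $\nabla^aX_i^b=(\nabla^a\phi)X_i^b+\e^\phi\nabla^aY_i^b$ into \eqref{v3} and use \eqref{v2}. The result is
\begin{equation}\label{damp}
\frac1m\,\Box v=2\phi'\,\nabla^ar\nabla_av+f,\qquad \limsup\|f\|\le C .
\end{equation}
Take $Z^a=\chi_0\nabla^ar$, where $\chi_0\ge0$ is a fixed cutoff equal to $1$ for $r\le-\frac34\delta$ and supported in $r\le-\frac12\delta$. Since $\nabla^ar$ is timelike on $\partial_{\rm in}$, the boundary integrand in \eqref{energy} is positive definite in $\dd v$. Hence
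\[
\limsup\frac1m\langle\Box v,Zv\rangle\le0,\qquad \|\dd v\|^2_{L^2(\partial_{\rm in})}=O(m).
\]
Let $0\le\chi\le1$ be a cutoff equal to $1$ near $\partial_{\rm in}$ and supported where $\phi'=\eta$. The first inequality, together with \eqref{damp} and $\phi'\ge0$, yields
\begin{equation}\label{normal}
\limsup\int_O\chi\,|\nabla^ar\nabla_av|^2\le C/\eta .
\end{equation}
The trace inequality gives $\|v\|^2_{L^2(\partial_{\rm in})}\le C\|v\|\,\|v\|_{H^1}=o(1/m)$. Each term on the right side of
\[
\int_O\chi\,\nabla^av\cdot\nabla_av=-\langle\chi\Box v,v\rangle-\langle\nabla^a\chi\nabla_av,v\rangle-\int_{\partial_{\rm in}}v\cdot\nabla^ar\nabla_av
\]
therefore tends to zero. For $r\le-\frac12\delta$ the form $g^{ab}+C\,\nabla^ar\nabla^br$ is positive definite, if $C$ is large enough. With \eqref{normal}, this gives
\begin{equation}\label{half}
\limsup\int_O\chi\,|X_{i_0}v|^2\le C/\eta\le\tfrac12 .
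\end{equation}
The last inequality is our choice of $\eta$.

\medskip
\emph{Step 2: the defect measure.} Let $\mu$ be the defect measure of $v$ in $H^1$. On a compact subset of $O\setminus S$, Lemma 4 of Appendix~\ref{sA} gives $|\dd w_J|\le C^{m+1}m!$. This is $o(B_m)$, so $\dd v\to0$ uniformly there. Thus $\mu$ lies over $S_\delta$, and no mass is lost at the outer boundary. Since $\|X_{i_0}v\|\to1$, eq.~\eqref{half} shows that $\mu\ne0$.

If $P$ has order zero, then $\langle P\Box v,v\rangle=O(m)\,o(1/m)\to0$. By \eqref{mdm}, $(k^ak_a)\,\mu=0$. Hence $\mu$ is concentrated on $\pm\Z(S_\delta)$.

\medskip
\emph{Step 3: a frequent letter measures the highest frequency $\mu$-almost everywhere.} Let $i$ be frequent, and fix $l$. Delete $l$ occurrences of $i$ from $J$, obtaining a word $L$. By Lemma 1(a), $\hat w_L$ has a defect measure $\nu$ in $H^{l+1}$ along a subsequence, and
\[
\int\omega_{i'}^{2l+2}\,\dd\nu\le1\qquad\text{for every letter } i'.
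\]
By parts (a) and (b), $X_i^l\hat w_L-v\to0$ in $H^1$, so $\mu=\omega_i^{2l}\nu$. For $0<c<1$ it follows that
\[
\int_{\{|\omega_i|\le c|\omega_{i'}|\}}\omega_{i'}^2\,\dd\mu\le c^{2l}.
\]
The left side does not depend on $l$, so it vanishes. As $c$ and $i'$ are arbitrary, $|\omega_i|=\max_{i'}|\omega_{i'}|$ holds $\mu$-almost everywhere.

\medskip
\emph{Step 4: the contradiction.} Let $V^a$ be a future-directed timelike stationary field. Let $\chi_1\ge0$ have compact support in the interior of $O$, with $\int\chi_1\,\dd\mu>0$. For $Z^a=\chi_1V^a$, eq.~\eqref{energy} gives $m^{-1}\langle\Box v,Zv\rangle\to0$. By \eqref{v2} and \eqref{v3},
\[
\sum_i\theta_i\big\langle(\nabla^aX_i^b)\nabla_a\nabla_bv_i,\ ZX_iv_i\big\rangle\longrightarrow0 .
\]
Let $\nu_i$ be the defect measure of $v_i$ in $H^2$, so that $\mu=\omega_i^2\nu_i$. Passing to the limit, we find
\[
0=\sum_i\theta_i\int\chi_1\,\omega_V\,\omega_i\,\dot\omega_i\,\dd\nu_i
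=\sum_i\theta_i\int\chi_1\,\omega_V\,\frac{\dot\omega_i}{\omega_i}\,\dd\mu .
\]
The function $\omega_V\dot\omega_i/\omega_i$ is even in $k^a$, and $\omega_V>0$ for future-directed null $k^a$. By Steps 2 and 3 and by \eqref{RS}, this function is strictly negative $\mu$-almost everywhere, for each frequent $i$. The right side is therefore negative, which is absurd. \hfill$\Box$

\medskip
For the $\lambda$ given by Lemma 2, the derivation of \eqref{sob} from \eqref{iter} is valid for all $j$. Thus $\sup_O|w_I|\le CB_{|I|+s}$, and so $|\nabla^j\Psi|\le C^{j+1}j!$ on $O$. By Lemma 4, the metric and $\Psi$ are analytic in the interior of $O$. Hence $S_0$ is empty.

It remains to show that $H$ is analytic, for which we follow the argument in~\cite{CC}. Cut $H$ near a given point by an analytic spacelike hypersurface. The intersection is smooth and has vanishing null expansion. Written as a graph, it solves a quasilinear elliptic equation of mean curvature type with analytic coefficients, so it is analytic~\cite{M}. Near the given point, $H$ is swept out by null geodesics normal to this intersection, so it is analytic too. We have obtained the following theorem.

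\paragraph{Theorem 1:} Let $(M,g_{ab})$ be a smooth regular stationary vacuum black hole of dimension $n\ge4$. Suppose that the red-shift condition holds on $\E$, or merely on a compact subset of $\E$ containing all points of $\E$ at which $g_{ab}$ is not analytic. Then $g_{ab}$ is analytic on an invariant neighborhood of $\D\cup H$, and $H$ is an analytic hypersurface.

\section{Proof of existence of the additional Killing fields}\label{s3}

Theorems 1 and 2 of~\cite{HIW} concern an asymptotically flat stationary vacuum black hole with a horizon $H\cong\mr\times\Sigma$, where $\Sigma$ is compact and $\kappa\ne0$. They establish the conclusions stated below when $g_{ab}$ and $H$ are analytic. Analyticity is used there only near $H$ and in $\D$, which is where Theorem 1 provides it. We therefore have:

\paragraph{Theorem 2:} Under the hypotheses of Theorem 1, there is a Killing field $K^a$, defined on a region containing $H$ and all of $\D$, which is normal to $H$ and commutes with $t^a$. If the black hole is rotating, there are also $N\ge1$ Killing fields $\varphi^a_{(1)},\dots,\varphi^a_{(N)}$ on such a region, which commute with each other and with $t^a$, have $2\pi$-periodic orbits, and satisfy
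\[
t^a=K^a+\Omega_1\varphi^a_{(1)}+\dots+\Omega_N\varphi^a_{(N)}
\]
for constants $\Omega_i$ with irrational ratios.

\bigskip
We now relate the red-shift condition to trapping. A zero-energy null geodesic is called \emph{trapped} if it is inextendible and its projection stays in a compact subset of $\D/\mr$.

By a \emph{symmetric model} we mean a smooth stationary Lorentzian metric on $\mr\times Q$, together with an invariant domain $\D$ with smooth boundary $H$. We require a finite-dimensional space ${\mathfrak k}$ of stationary Killing fields, tangent to $H$, with two properties. At each point of $\D$, some element of ${\mathfrak k}$ is timelike. Some $K\in{\mathfrak k}$ is a future-directed null normal of $H$, with constant surface gravity $\kappa>0$. A model need not satisfy any field equations.

\paragraph{Lemma 3.} A symmetric model satisfies the red-shift condition on every compact ${\mathcal C}\subset(\D\cup H)/\mr$ if and only if it has no trapped zero-energy null geodesic.

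\medskip
\noindent{\bf Proof}: Choose a future-directed timelike stationary field $V^a$ with $V^aK_a=-1$ on $H$. Then $\dot\omega_V(K)=-\kappa$ on $H$. Let ${\mathcal N}$ be the sphere bundle over $Q$ of null vectors with $\omega_V=1$, and regard $\Z({\mathcal C})$ as a subset of it. The geodesic flow induces a flow on ${\mathcal N}$. Give ${\mathfrak k}$ a Euclidean norm, and define the momentum $J(k)\in{\mathfrak k}^*$ by $J(k)(L)=\omega_L(k)$. It is conserved along geodesics. A future-directed causal vector over $\D\cup H$ has $J=0$ precisely when it is a multiple of $K^a$ at a point of $H$.

Suppose a geodesic is trapped. On it $\omega_V$ is comparable to the constant $|J|$, so the geodesic is affinely complete. If \eqref{RS} held on the closure of its projection, then by compactness $\max_i|\omega_i|$ would decrease at a rate bounded away from zero for all time. This is impossible.

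Conversely, suppose there is no trapping, and fix ${\mathcal C}$. Choose $\epsilon>0$ so that $\dot\omega_V\le-\kappa/2$ on the part of $\Z({\mathcal C})$ where $|J|\le\epsilon$. Let $\Z'$ be the part where $|J|\ge\epsilon$. The compact set $\Z'$ contains no complete orbit. Indeed, the closure of such an orbit would consist of complete orbits. None of these could meet $H$, since it would do so transversally and leave ${\mathcal C}$. The orbit would thus be trapped.

We next construct an escape function, in the usual way~\cite{DH}. By compactness there is a $\tau$ such that every orbit starting in $\Z'$ reaches the complement of $\Z'$ within time $\tau$. Cut off the generator of the flow outside a neighborhood of $\Z'$, and call the resulting complete flow $\psi_\sigma$. Choose a smooth function $0\le\chi\le1$ on ${\mathcal N}$ with $\{\chi=1\}=\Z'$, and put
\[
b=\frac1\tau\int_0^\tau(\tau-\sigma)\,\chi\circ\psi_\sigma\,\dd\sigma .
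\]
On $\Z'$ we have $\dot b=-1+\tau^{-1}\int_0^\tau\chi\circ\psi_\sigma\,\dd\sigma<0$. Let $a$ be a smooth function on ${\mathcal N}$ that equals $|J|\,b$ near $\Z'$, and extend it with homogeneity one. Then $\dot a<0$ on $\Z'$. Define on ${\mathcal N}$
\[
\Phi_0=\max(|J|,\epsilon),\qquad \Phi=\Phi_0+\epsilon'a,
\]
where $\epsilon'>0$ will be small. We claim that, for each $k_0\in\Z({\mathcal C})$, there is a stationary field $X^a$ of compact support in $Q$ with
\begin{equation}\label{touch}
|\omega_X|\le\Phi\ \text{ over }{\mathcal C},\ \text{ with equality only at }k_0,\qquad \omega_X\dot\omega_X(k_0)<0 .
\end{equation}

Let $x_0$ be the base point of $k_0$. If $k_0\in\Z'$, let $L^a$ be the unit element of ${\mathfrak k}$ with $\omega_L(k_0)=|J(k_0)|$. Otherwise let $L^a=\epsilon V^a$. In both cases $\omega_L\le\Phi_0$, with equality at $k_0$. Furthermore
\begin{equation}\label{gap}
\Phi_0+\omega_L\ge c>0\quad\text{on the fiber over }x_0,
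\end{equation}
with $c$ independent of $k_0$. This is clear for $L^a=\epsilon V^a$. For $k_0\in\Z'$, the left side is non-negative, and a zero at $k$ would mean $J(k+\sigma k_0)=0$ for some $\sigma>0$. Then $k+\sigma k_0$ would be a multiple of the null vector $K$, and so would $k_0$, contradicting $J(k_0)\ne0$. Compactness of $\Z'$ now gives \eqref{gap}.

Use a local stationary orthonormal frame whose timelike leg is parallel to $V^a$, and label the fibers of ${\mathcal N}$ by unit vectors $y\in\mr^{n-1}$. The functions $\omega_Y$, for stationary fields $Y^a$, are exactly the smooth functions of $(x,y)$ that are affine in $y$. Extend $a$ smoothly off the unit sphere. Take its first order Taylor polynomial at $k_0=(x_0,y_0)$, and subtract $C(|x-x_0|^2+|y-y_0|^2)$. The result is affine in $y$ on the sphere, since $|y-y_0|^2=2-2y\cdot y_0$ there. For large $C$ we obtain a field $Y^a$ near $x_0$ with $\omega_Y\le a$, and with equality only at $k_0$. In particular $\dot\omega_Y(k_0)=\dot a(k_0)$. Using finitely many charts, we can bound $Y^a(x_0)$ uniformly in $k_0$.

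Put $X^a=L^a+\epsilon'Y^a$ near $x_0$. Then $\omega_X\le\Phi$, with equality only at $k_0$. If $\epsilon'$ is small, independently of $k_0$, then $\Phi>0$ over ${\mathcal C}$, and \eqref{gap} gives $\omega_X>-\Phi$ over $x_0$ and hence over a neighborhood of it. At $k_0$, the derivative $\dot\omega_X$ equals $\epsilon'\dot a<0$ in the first case. In the second case it is at most $-\epsilon\kappa/2+\epsilon'\dot a$, which is negative for small $\epsilon'$. Multiplying $X^a$ by a cutoff with values in $[0,1]$ and equal to $1$ near $x_0$ proves \eqref{touch}.

Finally, multiply each such $X^a$ by a constant slightly larger than $1$. The set $\{|\omega_X|>\Phi\}$ in $\Z({\mathcal C})$ is then a neighborhood of $k_0$, so small that $\omega_X\dot\omega_X<0$ on it. Choose finitely many fields $X_i^a$ for which these sets cover $\Z({\mathcal C})$. Any index attaining the maximum in \eqref{RS} has $|\omega_i|>\Phi$, and hence $\omega_i\dot\omega_i<0$. \hfill$\Box$

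\medskip
Lemma 3 and the openness of the red-shift condition give the following theorem. The examples in it are verified in Appendix~\ref{sB}.

\paragraph{Theorem 3:} Let $g^0_{ab}$ be a symmetric model with no trapped zero-energy null geodesic, and let ${\mathcal C}$ be a compact subset of its $(\D\cup H)/\mr$. There is an $\epsilon>0$ with the following property. Let $(M,g_{ab})$ be a smooth regular stationary vacuum black hole. Suppose that a neighborhood of its closed ergoregion can be identified with an open subset of the model, preserving $t^a$ and the time orientation, so that $\E\subset{\mathcal C}$ and
\[
|g-g^0|+|\nabla^0(g-g^0)|<\epsilon\quad\text{on }\E ,
\]
in a fixed stationary Riemannian norm. Then the conclusions of Theorems 1 and 2 hold for $(M,g_{ab})$. One may take for $g^0_{ab}$ any non-extremal Myers-Perry black hole with $n$ odd, any Myers-Perry black hole with $n$ even and at least two vanishing rotation parameters, or any Emparan-Reall black ring.

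\paragraph{Remarks:}

1) Already the case of a single vector field in \eqref{RS} has a natural meaning. Consider the pairs $(\omega_X,-\dot\omega_X)$ of continuous functions on the normalized set $\Z(\E)$. They form a linear space. By the Hahn-Banach theorem, this space contains a pair of positive functions unless there are non-negative measures $\mu$ and $\nu$, not both zero, with $\int\dot\omega_X\,\dd\mu=\int\omega_X\,\dd\nu$ for all $X^a$. Taking $X^a$ timelike shows that $\mu\ne0$. The identity says that the stationary distribution $T^{ab}=\int k^ak^b\,\dd\mu$ satisfies $\nabla_aT^{ab}=-\int k^b\,\dd\nu$. This describes a steady test gas of zero-energy photons, which may collide and be absorbed but has no source. \emph{A regular rotating black hole that cannot hold such a gas is therefore axisymmetric.}

2) No foliation by pseudo-convex hypersurfaces is assumed in Theorems 1--3, although the examples of Appendix~\ref{sB} happen to have one. The ergosurface may be singular, and $\E$ may have components that do not meet the horizon.

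3) Lemma 3 uses the conserved quantity $|J|$ to turn an escape function into a maximum of linear functions of $k^a$. For a metric far from every symmetric model, we do not know whether non-trapping alone implies rigidity when $n>4$.

\section{Matter fields}\label{s4}

The proof of Theorem 1 used the field equations for three things: the two properties of $H$ quoted from~\cite{HIW}, analyticity where $t^a$ is timelike, and eq.~\eqref{wave}. Consider now Einstein's equation with a cosmological constant $\Lambda$ and a stationary source-free Maxwell field $F_{ab}$. The properties of $H$ are obtained in section 4 of~\cite{HIW}, and analyticity where $t^a$ is timelike is covered by Appendix~\ref{sA}. We let $S$ be the set where the pair $(g_{ab},F_{ab})$ is not analytic.

To obtain \eqref{wave}, take $\Psi=(R_{abcd},F_{ab},\nabla_aF_{bc})$. Maxwell's equations give $\Box F=R*F$, and hence
\[
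\Box\nabla F=R*\nabla F+F*\nabla R .
\]
The Ricci tensor is a constant multiple of the metric plus $F*F$, so the Bianchi identity gives
\[
\Box R=R*R+\nabla F*\nabla F+F*\nabla(\nabla F).
\]
This system has the form \eqref{wave}, and Lemmas 1 and 2 apply as they stand. Lemma 3 involves no field equations. Using the analytic rigidity theorems of section 4 of~\cite{HIW}, we conclude:

\paragraph{Theorem 4:} Theorems 1--3 hold also for asymptotically flat solutions of the Einstein-Maxwell equations with a stationary Maxwell field. In that case $F_{ab}$ is analytic as well, and is invariant under $K^a$. They hold also for asymptotically anti-de Sitter vacuum solutions with $\Lambda<0$ and simply connected $\D$.

\appendix

\section{Criteria for analyticity}\label{sA}

The following criterion is familiar in Riemannian geometry (cf.~\cite{B}). Norms denote the largest component in a fixed smooth frame. A change of frame alters the norm of $\nabla^j\Psi$ by a factor of at most $C^{j+1}$.

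\paragraph{Lemma 4.} Let $\Psi$ be a finite list of smooth covariant tensor fields that includes the Riemann tensor. Then $g_{ab}$ and $\Psi$ are analytic in some chart around $x$ if and only if $|\nabla^j\Psi|\le C^{j+1}j!$ for all $j$ on a neighborhood of $x$.

\medskip
\noindent{\bf Proof}: Suppose they are analytic. Extend $\Psi$ and the Christoffel symbols to bounded holomorphic functions on a polydisc of radius $2\rho$. Take $j$ covariant derivatives, shrinking the radius by $\rho/j$ each time. By Cauchy's inequality, each step multiplies the largest component by at most $Cj$. This gives the bound.

Conversely, assume the bound. Choose a frame at $x$ and transport it parallelly along the geodesics $\tau\mapsto\exp_x(\tau y)$. Let $\Psi(y)$ be the components of $\Psi$ in this frame at $\exp_xy$. The $j$-th derivative of $\Psi(\tau y)$ in $\tau$ is $\nabla^j\Psi$ contracted $j$ times with the tangent of the geodesic, so it is at most $C(C|y|)^jj!$. By Taylor's theorem,
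\[
\Psi(y)=\sum_{j\ge0}\frac1{j!}\,y^{a_1}\cdots y^{a_j}\,\nabla_{a_1}\cdots\nabla_{a_j}\Psi(x)
\]
for small $y$, and this power series converges absolutely. In particular, the Jacobi equation along $\exp_x(\tau y)$, written in the parallel frame, has coefficients analytic in $(\tau,y)$. The coordinate vectors $\partial/\partial y^\mu$ are the values at $\tau=1$ of solutions with constant initial data, so their frame components are analytic. Hence $g_{ab}$ and $\Psi$ are analytic in the normal coordinates $y^\mu$. \hfill$\Box$

\medskip
Any chart in which $g_{ab}$ is analytic is analytically related to normal coordinates. Such charts therefore form an analytic atlas. Killing fields are analytic in this atlas, since they satisfy the Jacobi equation along every geodesic.

We also recall why a stationary solution is analytic where $t^a$ is timelike~\cite{MzH}. There $\Box$ is elliptic on stationary functions. By solving scalar elliptic equations locally, one finds harmonic coordinates in which $t^a=(\partial/\partial x^0)^a$, and a stationary vector potential in Lorenz gauge. The Einstein-Maxwell equations, for any $n$ and $\Lambda$, then form an analytic quasilinear elliptic system in $x^1,\dots,x^{n-1}$. Smooth solutions of such a system are analytic~\cite{M}.

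\section{Zero-energy null geodesics in the examples}\label{sB}

In each example, ${\mathfrak k}$ is spanned by $t^a$ and the standard commuting rotations, and $H$ is well known to be a Killing horizon with $\kappa>0$. We check that the symmetry orbits in $\D$ are timelike and that no zero-energy null geodesic is trapped. In $5$ dimensions these geodesics have been analyzed before; see~\cite{LMTT,Du}.

\paragraph{Myers-Perry black holes.} Let $A$ be an antisymmetric matrix on $\mr^{n-1}$ with eigenvalues $\pm{\rm i}a_j$, $a_j\ge0$, and one further zero eigenvalue if $n$ is even. Put $G=(r^2-A^2)^{-1}$, and define $r(x)>0$ by $x\cdot Gx=1$. The Kerr-Schild form of the solution~\cite{MP} with mass parameter $\mu>0$ is
\begin{gather*}
g=-(\dd x^0)^2+|\dd x|^2+\frac wF\big(\dd x^0+(r-A)Gx\cdot\dd x\big)^2,\\
F=r^2|Gx|^2,\qquad w=\frac{\mu r^2}{\det(r+A)} .
\end{gather*}
The horizon is at the largest root $r_+>0$ of $w=1$. In the cases considered this root is simple, and $0<w<1$ for $r>r_+$.

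For a covector $p$ of zero energy, put
\[
P=r\,p\cdot Gx,\qquad {\mathcal A}=-p\cdot AGx,\qquad {\mathcal B}=F|p|^2-P^2=F|p_\parallel|^2,
\]
where $p_\parallel$ is the part of $p$ tangent to the ellipsoid of constant $r$. Then
\begin{equation}\label{ham}
F\,g^{ab}p_ap_b=(1-w)\Big(P-\frac{w{\mathcal A}}{1-w}\Big)^2+U,\qquad U={\mathcal B}-\frac{w{\mathcal A}^2}{1-w}.
\end{equation}
The function ${\mathcal A}$ is a linear combination of the angular momenta, with coefficients depending only on $r$. So \eqref{ham} is positive definite on the covectors that annihilate the symmetry orbits, and the orbits are timelike for $r>r_+$.

Use \eqref{ham} as a Hamiltonian. Since $\nabla r=rGx/F$, we have $\{r,P\}=1$ and $\{r,{\mathcal A}\}=\{r,{\mathcal B}\}=0$. Also $U$ commutes with the angular momenta. At a point where $\dot r=0$, it follows that
\[
\ddot r=-2(1-w)\,U',\qquad U'=\{U,P\}.
\]
We show that $U'>0$ at every such point of a null geodesic. Then $r$ cannot have a minimum on the closure of a trapped orbit, so there is no trapped orbit.

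At such a point $U=0$ and $p_\parallel\ne0$. Rescale the solution so that $r=1$ there. Put $e=p_\parallel/|p_\parallel|$ and $\nu=Gx/|Gx|$, and write $w=\cos^2\beta$ with $0<\beta<\pi/2$. After changing the sign of $p$ if necessary, $U=0$ reads $e\cdot A\nu=\tan\beta$. The flow of $P$ is the cotangent lift of $x'=rGx$, and it preserves the angular momenta. Along it, at the point in question,
\begin{gather*}
\frac{F'}F=2-2\,\nu\cdot G\nu,\qquad \frac{(|p_\parallel|^2)'}{|p_\parallel|^2}=-2\,e\cdot Ge,\\
\frac{{\mathcal A}'}{\mathcal A}=-2\,\frac{e\cdot AG\nu}{e\cdot A\nu},\qquad \frac{w'}w=2-{\rm tr}\,G .
\end{gather*}
With the unit vector $\zeta=(e+{\rm i}\nu)/\sqrt2$, these combine to give
\[
\frac{U'}{2{\mathcal B}}=\frac{\frac12{\rm tr}\,G-1}{\sin^2\beta}+\zeta^*\big(1-2G-2{\rm i}\cot\beta\,AG\big)\zeta .
\]
Write $a_j=\tan\vartheta_j$ with $0\le\vartheta_j<\pi/2$. The Hermitian matrix in parentheses has eigenvalues $\sin(\pm2\vartheta_j-\beta)/\sin\beta$. (For even $n$ the extra direction behaves as $\vartheta_j=0$, which already occurs in the cases considered.) The lower sign gives the smaller eigenvalue, and $\sin\beta\sin(2\vartheta_j+\beta)=\sin^2(\vartheta_j+\beta)-\sin^2\vartheta_j$. It therefore suffices to prove, for each $j$, that
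\begin{equation}\label{ineq}
\Gamma_j:=\tfrac12{\rm tr}\,G-\cos^2\vartheta_j>\sin^2(\vartheta_j+\beta).
\end{equation}

This is clear if $\Gamma_j>1$. That covers even $n$ with two vanishing rotation parameters, where $\Gamma_j\ge3/2$. For odd $n$ we have $\Gamma_j=\sum_{i\ne j}\cos^2\vartheta_i$, and we may suppose that $\Gamma_j=\sin^2\gamma$ with $0\le\gamma\le\pi/2$. Since $r_+<1$ is a simple root, there is a $z\in(0,1)$ with $w>1$ at $r^2=z$. Hence
\begin{align*}
\cos^2\beta&>\frac1z\prod_i\big(1-(1-z)\cos^2\vartheta_i\big)\\
&\ge\frac1z\,(\sin^2\vartheta_j+z\cos^2\vartheta_j)(\cos^2\gamma+z\sin^2\gamma)\ \ge\ \cos^2(\gamma-\vartheta_j).
\end{align*}
Here we used $\prod(1-c_i)\ge1-\sum c_i$ for the factors with $i\ne j$, and then the Cauchy-Schwarz inequality. The product in the first line is less than $z$, and is at least $1-(1-z)(\cos^2\vartheta_j+\sin^2\gamma)$. So $\cos^2\vartheta_j+\sin^2\gamma>1$, i.e., $\gamma>\vartheta_j$. It follows that $\vartheta_j+\beta<\gamma\le\pi/2$, which is \eqref{ineq}.

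\paragraph{Black rings.} We use the standard coordinates $(t,\psi,y,x,\phi)$ and parameters of the review in~\cite{ER}, with $0<\nu<1$ and $\lambda=2\nu/(1+\nu^2)$. Put $z=-y$ and $\Delta=(z^2-1)(1-\nu z)$. The exterior is $1\le z<1/\nu$, and $t^a$ is timelike for $z<1/\lambda$. The $(t,\psi)$ block of the metric has determinant $-R^2\Delta/(x-y)^2$, so the symmetry orbits are timelike for $z\ge1/\lambda$ as well.

Up to a positive factor, the zero-energy Hamiltonian is
\[
\Delta\,p_z^2-W(z)\,p_\psi^2+{\mathcal H}_2,\qquad W=\frac{\lambda z-1}{\Delta},
\]
where ${\mathcal H}_2$ is the Hamiltonian of a Riemannian metric on the $(x,\phi)$ sphere and does not depend on $z$. For $1/\lambda<z<1/\nu$,
\[
\frac{W'}W=\Big(\frac1{z-1/\lambda}-\frac1{z-1}\Big)+\Big(\frac1{1/\nu-z}-\frac1{z+1}\Big)>0,
\]
because $1/\lambda>1$ and $2z>2/\lambda>1/\nu$. Also $W'(1/\lambda)>0$. At a point of a zero-energy null geodesic where $\dot z=0$, we have $p_z=0$ and $p_\psi\ne0$. Thus $\ddot z=2\Delta W'p_\psi^2>0$. So $z$ cannot have a maximum on the closure of a trapped orbit, and again there is no trapped orbit.

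\end{document}
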